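\documentclass{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PL}{\textup{PL}}
\newcommand{\SO}{\textup{SO}}
\renewcommand{\epsilon}{\varepsilon}

\title[Simple left orderable groups without free subgroups]
{Finitely generated simple left orderable groups without free subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study groups of piecewise linear homeomorphisms of $\R$ that are built from a minimal free action of the infinite dihedral group on a compact space.
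We show that each of these groups contains a finitely generated infinite simple subgroup.
We also show that if the dihedral action has a Borsuk--Ulam property, then the group has no non abelian free subgroups.
As a first application, we disprove Linnell's conjecture that a left orderable group without non abelian free subgroups is locally indicable.
There are continuum many finitely generated simple counterexamples, and they can be made to need arbitrarily many generators.
As a second application, we obtain a group of homeomorphisms of a closed $3$-manifold that has neither an invariant probability measure nor a non abelian free subgroup.
\end{abstract}

\maketitle

\section{Introduction}

Call a triple $(Y,a,b)$ a \emph{mirror system} when:
\begin{enumerate}
\item $Y$ is an infinite compact subset of a Euclidean space.
\item $a$ and $b$ are continuous involutions of $Y$ without fixed points.
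\item The homeomorphism $T=ba$ is minimal, i.e. all its orbits are dense.
\end{enumerate}
The maps
$$\hat a(y,s)=(ay,-s)\qquad \hat b(y,s)=(by,2-s)$$
generate an infinite dihedral group $\Delta$ acting on $Y\times \R$.
Let $\PL(Y)$ be the group of homeomorphisms $g$ of $Y\times\R$ such that:
\begin{enumerate}
\item $g(y,s)=(y,g_y(s))$, where $g_y$ is an increasing homeomorphism of $\R$ that is piecewise linear on each compact interval.
\item $g$ commutes with $\Delta$.
\item The number of breakpoints of $g_y$ in $[0,1]$ is bounded independently of $y$.
\end{enumerate}
This group acts faithfully on each line $\{y\}\times \R$, so it is left orderable (Lemma \ref{faithful}).
Our first result holds for every mirror system.

\begin{thm}\label{structure}
Let $(Y,a,b)$ be a mirror system, and let $K$ be a finitely generated subgroup of $\PL^+([0,1])$.
Then $\PL(Y)$ has a subgroup $G$ such that:
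\begin{enumerate}
\item $G$ acts minimally on each line $\{y\}\times \R$.
\item $G$ is finitely generated.
\item $G$ is simple.
\item $G$ contains a copy of $K$.
\end{enumerate}
\end{thm}

Our second result depends on the topology of $Y$.
A map $\tau:Y\times \R\to \R^k$ is \emph{odd} if $\tau\circ \hat a=\tau\circ\hat b=-\tau$.
The mirror system is \emph{$k$-essential} if every continuous odd map $Y\times \R\to \R^k$ has a zero.
In subsection \ref{Examples} we give an explicit $2$-essential system on the torus, and a $k$-essential system for each $k$.

\begin{thm}\label{nofree}
Let $(Y,a,b)$ be a $k$-essential mirror system, where $k\geq 2$. Then:
\begin{enumerate}
\item Every $k$-generated subgroup of $\PL(Y)$ fixes a point of $Y\times \R$ and is bi-orderable.
\item $\PL(Y)$ has no non abelian free subgroups.
\end{enumerate}
\end{thm}

Our interest in these groups comes from a problem about orderability.
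A group is \emph{locally indicable} if each of its non trivial finitely generated subgroups maps onto $\Z$.
Such groups are left orderable.
The converse fails, by examples of Thurston \cite{Thurston} and Bergman \cite{Bergman}, and these examples contain free subgroups.
The converse does hold for solvable groups (Chiswell and Kropholler \cite{CK}), for elementary amenable groups (Linnell \cite{Linnell99}), and for all amenable groups (Morris \cite{Morris}, see also Deroin \cite{Deroin}).
In 2001 Linnell conjectured that the following question has a positive answer, and verified this for a large class of groups \cite{Linnell01}.
(See also the problem list \cite{Navas}.)

\begin{question}\label{Q}
Is every left orderable group without non abelian free subgroups locally indicable?
\end{question}

To our knowledge the question has remained open.
By the theorem of Morris, a counterexample must be nonamenable.
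Left orderable nonamenable groups without free subgroups were found by Monod \cite{Monod} and by Lodha and Moore \cite{LM}, and Thompson's group $F$ has recently been shown to be another \cite{OpenAI, KL}.
All of these are locally indicable.
We answer Question \ref{Q} in the negative, even for simple groups.

\begin{thm}\label{main}
There is a finitely generated infinite simple group that is left orderable and has no non abelian free subgroups.
In particular, Linnell's conjecture is false.

Moreover, for each $k\geq 2$ there are continuum many isomorphism types of such groups in which every $k$-generated subgroup is proper and bi-orderable.
\end{thm}

The proof does not use the nonamenability of $F$.
Finitely generated simple groups that need more than two generators were first constructed by Guba \cite{Guba}, by quite different methods.

The second application concerns the theorem of Margulis \cite{Margulis} that a group of homeomorphisms of the circle either preserves a probability measure or has a non abelian free subgroup.
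This alternative fails in dimension three.

\begin{cor}\label{maincor}
There is a closed $3$-manifold with a minimal action by homeomorphisms of a finitely generated simple group, such that the group has no non abelian free subgroups and preserves no Borel probability measure.
\end{cor}

Parts of our argument resemble the mechanism behind Lodha's coherent actions \cite{Lodha}.
There, solvable germs at the fixed ends $\pm\infty$ force iterated commutators to have compact support.
Minimality carries these supports everywhere, and Higman's argument \cite{Higman} then gives a simple derived subgroup.
For Question \ref{Q} the fixed ends are an obstacle: in the known examples, the germs that rule out free subgroups also supply homomorphisms onto $\Z$.
In our groups, the fixed point depends on the subgroup.
Any two elements of $\PL(Y)$ have a common fixed point for topological reasons, while the whole group has none.
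To exploit such a point we prove a uniform version of the theorem of Brin and Squier \cite{BS} (Proposition \ref{law}).

The closest earlier constructions are the finitely generated simple left orderable groups of Hyde and Lodha \cite{HL} and of Matte Bon and Triestino \cite{MBT}, together with the dihedral version of Le Boudec and Matte Bon \cite{LBMB}.
The definition of $\PL(Y)$ is modelled on these, and the use of a reflection symmetry to give each single element a fixed point goes back to \cite{HL}.
In all of them the role of $Y$ is played by a Cantor set, and such a system is never $2$-essential (Remark \ref{cantor}).

\section{Preliminaries}

Groups act on the left, $[g,h]=ghg^{-1}h^{-1}$, and $H'$ is the derived subgroup of $H$.
We write $\mathbb{F}_2$ for the free group of rank two.
The groups $\PL^+([0,1])$ and $\PL^+(\R)$ consist of the increasing piecewise linear homeomorphisms with finitely many breakpoints.

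Let $(Y,a,b)$ be a mirror system.
The group $\Delta$ acts on the factor $\R$ as the group generated by the reflections in the integers.
So its action on $Y\times\R$ is proper, with compact fundamental domain $Y\times[0,1]$.
Its action on the factor $Y$ is free.
Indeed, $T$ has no periodic points, and each reflection in $\Delta$ is conjugate to $\hat a$ or $\hat b$.

\begin{lem}\label{faithful}
$\PL(Y)$ is a group, and for each $y\in Y$ the homomorphism $g\mapsto g_y$ is injective.
In particular, $\PL(Y)$ is left orderable.
\end{lem}

\begin{proof}
Let $g\in \PL(Y)$.
The function $|g_y(s)-s|$ is continuous and $\Delta$-invariant, hence bounded.
Since $g$ commutes with $\Delta$, the number of breakpoints of $g_y$ in an interval is bounded in terms of $g$ and the length of the interval.
These two facts show that the bound on breakpoints passes to products and inverses.

Since $g$ commutes with $\hat b\hat a$, we have
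\begin{equation}\label{shift}
g_{T^jy}(s+2j)=g_y(s)+2j\qquad\text{for all }j\in\Z.
\end{equation}
If $g_y$ is the identity, then so is $g_z$ for all $z$ in the $T$-orbit of $y$.
This orbit is dense, so $g=1$.
Finally, every group of increasing homeomorphisms of $\R$ is left orderable.
\end{proof}

We say that $g\in\PL(Y)$ is \emph{supported in} $A\subset Y\times\R$ if the closure of the set of points moved by $g$ lies in $\Delta A$.
Elements supported in disjoint subsets of $Y\times(0,1)$ commute.

We fix the interval $$I=(\tfrac14,\tfrac34).$$
Each $f\in\PL^+([0,1])$ determines a unique \emph{constant} element of $\PL(Y)$, which acts as $f$ on $\{y\}\times[0,1]$ for every $y$.
We regard Thompson's group $F$ as a group of constant elements, by rescaling its standard action to $[\frac14,\frac34]$.
We need the following standard facts (see \cite{CFP}):
\begin{enumerate}
\item $F$ is generated by two elements, each of which is the identity on some open subinterval of $I$.
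\item $F'$ is the group of elements of $F$ with compact support in $I$. It is simple and non abelian.
\item For each $n$, the group $F'$ is transitive on increasing $n$-tuples of dyadic points of $I$.
\end{enumerate}
In particular, $F'$ acts minimally on $I$, and it can move any compact subset of $I$ into any open subinterval of $I$.
We also use Epstein's theorem that the group of all compactly supported piecewise linear homeomorphisms of $I$ is perfect \cite{Epstein}.

To count isomorphism types we use Lodha's rigidity theorem \cite[Theorem 1.2]{Lodha} in the following special case.
It applies because the actions in the statement are coherent.

\begin{thm}\label{rigidity}
Let $K_1,K_2<\PL^+([0,1])$ both contain the standard copy of Thompson's group on $[0,1]$.
Then every isomorphism $K_1\to K_2$ is conjugation by a homeomorphism of $[0,1]$.
\end{thm}

\subsection{Examples of mirror systems}\label{Examples}

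Fix an irrational number $\alpha$.

\begin{example}\label{torus}
Let $Y=\R^2/\Z^2$, and let
$$a(x_1,x_2)=(-x_1,\ x_2+\tfrac12)\qquad b(x_1,x_2)=(\alpha-x_1,\ x_2+2x_1-\alpha+\tfrac12).$$
\end{example}

\begin{lem}\label{torusessential}
Example \ref{torus} is a $2$-essential mirror system.
\end{lem}

\begin{proof}
Both maps are involutions.
Whenever one of them fixes the first coordinate of a point, it adds $\frac12$ to the second.
So neither has a fixed point.
We have
$$T^j(x_1,x_2)=(x_1+j\alpha,\ x_2-2jx_1-j^2\alpha),$$
so every $T$-orbit is dense by Weyl's equidistribution theorem.

Suppose that a continuous odd map to $\R^2$ has no zero.
Taking its argument, we obtain a continuous map $h:Y\times\R\to\R/\Z$ with $h\circ\hat a=h\circ \hat b=h+\frac12$.
The maps $h_0=h(\cdot,0)$ and $h_1=h(\cdot,1)$ are homotopic, and
$$h_0\circ a=h_0+\tfrac12\qquad h_1\circ b=h_1+\tfrac12.$$
So their common homotopy class is invariant under both $a$ and $b$.
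This class contains a unique character $mx_1+nx_2$ with $m,n\in\Z$.
Invariance under $a$ gives $m=-m$, and invariance under $b$ gives $m=2n-m$.
Hence $m=n=0$, and $h_0$ lifts to a continuous map $\theta:Y\to\R$.

The function $\theta\circ a-\theta$ takes values in $\frac12+\Z$.
Since $Y$ is connected, it is a non zero constant.
But it changes sign under $a$, which is a contradiction.
\end{proof}

This example suffices to answer Question \ref{Q}.
For larger $k$ we use the Baire category method of Glasner and Weiss \cite{GW}, keeping track of a symmetry.

\begin{lem}\label{sphere}
For each $k\geq 2$ there is a $k$-essential mirror system.
\end{lem}

\begin{proof}
Let $Y=\R/\Z\times S^k$ and $a(x,v)=(-x,-v)$.
For a continuous map $c:\R/\Z\to\SO(k+1)$, put
$$T_c(x,v)=(x+\alpha,\ c(x)v).$$
For a continuous map $u:\R/\Z\to \SO(k+1)$ that is even, i.e. $u(-x)=u(x)$, put $c_u(x)=u(x+\alpha)^{-1}u(x)$.
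Let $\mathcal{C}$ be the closure of the set of all such $c_u$ in the uniform metric.
Each $c_u$, and hence each $c\in\mathcal{C}$, satisfies
$$c(x-\alpha)c(-x)=1\ \text{ for all }x,\qquad c(-x)=1\ \text{ if }2x=\alpha\text{ in }\R/\Z.$$
It follows that for $c\in\mathcal{C}$ the map $b=T_ca$, given by $b(x,v)=(\alpha-x,-c(-x)v)$, is an involution without fixed points, and $ba=T_c$.
An odd map $Y\times\R\to\R^k$ restricts on $\{0\}\times S^k\times\{0\}$ to a map $S^k\to \R^k$ that is odd in the usual sense.
If it is continuous, it has a zero by the Borsuk--Ulam theorem.
It remains to find $c\in\mathcal{C}$ such that $T_c$ is minimal.

For a nonempty open set $W\subset Y$, let $\mathcal{C}_W$ be the set of $c\in\mathcal{C}$ such that every $T_c$-orbit meets $W$.
This set is open in $\mathcal{C}$, since $Y$ is compact.
We show that its closure contains each $c_u$.

Write $\bar u(x,v)=(x,u(x)v)$.
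The map $\bar u$ conjugates $T_{c_u}$ to $(x,v)\mapsto(x+\alpha,v)$.
So $c_u\in\mathcal{C}_W$ whenever the open set $\bar u(W)$ meets every circle $\R/\Z\times\{v\}$.
Given any even $u$, choose an open arc $A$ and a nonempty open set $O\subset S^k$ with $A\times O\subset\bar u(W)$.
Choose a path $\gamma:[-1,1]\to\SO(k+1)$ such that the sets $\gamma(r)O$ cover $S^k$.
For a positive integer $q$, define the even map
$$u_q(x)=\gamma(\cos 2\pi qx)\,u(x).$$
If $q$ is large, then $\cos 2\pi qx$ takes all values in $[-1,1]$ on $A$.
So $\bar u_q(W)$ meets every circle, and $c_{u_q}\in\mathcal{C}_W$.
If $q\to\infty$ along a sequence with $q\alpha\to0$ in $\R/\Z$, then $c_{u_q}\to c_u$ uniformly.

Thus each $\mathcal{C}_W$ is open and dense in the complete metric space $\mathcal{C}$.
By Baire's theorem, some $c$ lies in $\mathcal{C}_W$ for all $W$ in a countable basis.
For this $c$ the map $T_c$ is minimal.
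\end{proof}

\begin{remark}\label{cantor}
If $Y$ is a Cantor set, there are continuous functions $\eta_a,\eta_b:Y\to\{\pm1\}$ with $\eta_a\circ a=-\eta_a$ and $\eta_b\circ b=-\eta_b$.
The map $((1-s)\eta_a(y),\,s\eta_b(y))$ on $Y\times[0,1]$ extends to a continuous odd map without zeros.
So the system is not $2$-essential.
\end{remark}

\section{Algebraic properties of groups defined by mirror systems}

In this section we prove Theorem \ref{structure}.
We define a finitely generated group $H<\PL(Y)$, and show that $G=H'$ has the required properties.
There are four families of generators.

\smallskip
(1) The two generators of $F$ mentioned in the preliminaries.

\smallskip
(2) A finite set $E$ of constant elements, compactly supported in $I$, such that $\langle E\rangle'$ contains a copy of $K$.
To find $E$, rescale $K$ into a compact subinterval of $I$, and use Epstein's theorem to write its generators as products of commutators.

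\smallskip
(3) Choose continuous functions $\phi_1,\dots,\phi_d:Y\to[0,\frac1{32}]$ that separate the points of $Y$.
Let $h_j\in \PL(Y)$ be the element such that, on $[0,1]$, the map $(h_j)_y$ is the identity outside $[\frac5{16},\frac{11}{16}]$, is $s\mapsto s+\phi_j(y)$ on $[\frac38,\frac58]$, and is affine on the two remaining intervals.

\smallskip
(4) Put $\sigma_0=a$ and $\sigma_1=b$.
Both move every point of $Y$ by at least some $\delta>0$.
Choose a partition of unity $\chi_1,\dots,\chi_r$ on $Y$ whose closed supports $C_1,\dots,C_r$ have diameter less than $\delta/2$.
Then for $m\in\{0,1\}$,
\begin{equation}\label{star}
y\in C_i\ \text{ and }\ C_i\cap C_j\neq\emptyset\quad\Longrightarrow\quad \chi_j(\sigma_my)=0.
\end{equation}
We define $c_{i,m}$ and $e_{i,m}$ on $Y\times[m-\frac12,m+\frac12]$ by the following values, interpolating affinely between them:
\begin{itemize}
\item $(c_{i,m})_y$ fixes $m\pm\frac12$, and sends $m$ to $m+\frac14(\chi_i(y)-\chi_i(\sigma_my))$.
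\item $(e_{i,m})_y$ fixes $m$ and $m\pm\frac12$, and sends $m\pm\frac14$ to $m\pm\big(\frac14+\frac18(\chi_i(y)+\chi_i(\sigma_my))\big)$.
\end{itemize}
These maps commute with $(y,s)\mapsto(\sigma_my,2m-s)$.
So they extend, by $\Delta$-equivariance and then by the identity, to elements of $\PL(Y)$ supported in $C_i\times[m-\frac12,m+\frac12]$.

\smallskip
Let $H$ be the group generated by these four families.
Observe that:
\begin{equation}\label{gap}
\text{each generator is the identity on $Y\times J$ for some open interval $J\subset I$.}
\end{equation}
Let $B$ be the subgroup of elements of $H$ that are supported in $Y\times I$.
It contains $F'$, and each of its elements is supported in $Y\times J$ for some compact interval $J\subset I$.
We say that $g\in B$ is \emph{active at $y$} if $g_y$ moves a point of $I$.

\begin{lem}\label{conjugate}
Every compact subset of $Y\times(0,1)$ can be moved into $Y\times I$ by an element of $H$.
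Every generator of $H$ is conjugate in $H$ to an element of $B$.
\end{lem}

\begin{proof}
Let $e$ be the product of all the $e_{i,m}$.
For every $y$, the map $e_y$ fixes $0,\frac12,1$, moves each point of $(0,\frac12)$ to the right, and moves each point of $(\frac12,1)$ to the left.
By compactness, a large power of $e$ moves a given compact subset of $Y\times (0,1)$ into $Y\times I$.
This proves the first statement, and also the second for the families (1), (2) and (3).

Let $g$ be $c_{i,0}$ or $e_{i,0}$.
Choose $f\in F$ with $f(\frac12)=\frac38$.
By symmetry $f(-\frac12)=-\frac38$, so $fgf^{-1}$ is supported in $C_i\times[-\frac38,\frac38]$.
Let $c$ be the product of those $c_{j,0}$ for which $C_j$ meets $C_i$.
If $y\in C_i$, then by \eqref{star} no factor of $c_y$ moves a point of $(-\frac12,\frac12)$ to the left.
At least one factor has $\chi_j(y)>0$, so $c_y(s)>s$ on $(-\frac12,\frac12)$.
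By compactness, a large power of $c$ moves $C_i\times[-\frac38,\frac38]$ into $Y\times(0,\frac12)$.
Now the first statement applies.

For $c_{i,1}$ and $e_{i,1}$ argue in the same way, with $f(\frac12)=\frac58$ and a large negative power of the corresponding product of the $c_{j,1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure} parts (1) and (4)]
Part (4) holds by the choice of $E$.
For part (1), we claim that every point of every line $\{y\}\times\R$ lies in an open interval of that line on which some $H$-conjugate of $F'$ acts minimally.
Since $H$ commutes with $\Delta$, we may assume that the point is $(y,s)$ with $s\in[0,1]$.
If $s\in\{0,1\}$, then some $c_{i,s}^{\pm1}$ moves the point into $\{y\}\times(0,1)$.
By Lemma \ref{conjugate} it can then be moved into $\{y\}\times I$, where $F'$ acts minimally.
This proves the claim.

All conjugates of $F'$ lie in $H'$.
So a closed $H'$-invariant subset of a line is also open, and hence it is empty or the whole line.
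\end{proof}

The next proof is a direct form of a familiar argument with commuting generators from the theory of the Bieri--Neumann--Strebel invariant \cite{BNS}.

\begin{proof}[Proof of Theorem \ref{structure} part (2)]
Let $g_1,\dots,g_n$ be the generators of $H$, and let $J_1,\dots,J_n$ be intervals for them as in \eqref{gap}.
Choose a nondegenerate compact interval $J_0\subset I$ that is shorter than each $J_i$.
Using Lemma \ref{conjugate} and then conjugating by elements of $F$, we find conjugates $z_i$ of $g_i$ that are supported in pairwise disjoint subsets of $Y\times J_0$.
The group $Z=\langle z_1,\dots,z_n\rangle$ is abelian, and each $x_i=g_iz_i^{-1}$ lies in $H'$.

Let $P$ be generated by the elements $zx_iz^{-1}$, for $z\in Z$ and $1\leq i\leq n$.
Since $H$ is generated by $Z$ and the $x_i$, the subgroup $P$ is normal and $H/P$ is abelian.
Also $P\leq H'$, so $P=H'$.

Choose $f_i\in F$ with $f_i(J_0)\subset J_i\setminus J_0$.
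The group $f_iZf_i^{-1}$ commutes with $Z$ and with $g_i$, and hence with $x_i$.
It follows that $z\mapsto[z,f_i]$ is a homomorphism $Z\to H'$, and that
$$zx_iz^{-1}=[z,f_i]\,x_i\,[z,f_i]^{-1}.$$
Therefore $H'$ is generated by the finitely many elements $x_i$ and $[z_j,f_i]$.
\end{proof}

For simplicity we need elements with small supports.
This is the purpose of the generators $h_j$.

\begin{lem}\label{small}
Let $U\subset Y\times\R$ be an open set that meets the line $\{y_0\}\times\R$.
Then there is an element of $H'$ that is supported in $U$ and moves a point of $U$ on this line.
\end{lem}

\begin{proof}
Let $\epsilon>0$ and $1\leq j\leq d$, and suppose that $u\in B\cap H'$ is active at $y_0$.
Choose an open interval $J\subset[\frac38,\frac58]$ of length less than $\epsilon$.
Conjugating $u$ by an element of $F$ does not change the set of points at which it is active.
So we may assume that $u$ is supported in $Y\times(J_1+\phi_j(y_0))$, where $J_1$ is a compact subinterval of $J$.

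Choose $f\in F$ supported in $J$ with $f(J_1)\cap J_1=\emptyset$, and put $v=h_jfh_j^{-1}$.
The points of $I$ moved by $v_y$ lie in $J+\phi_j(y)$, and $v_{y_0}$ moves $J_1+\phi_j(y_0)$ off itself.
So $[u,v]\in B\cap H'$ is active at $y_0$.
Moreover, it can be active at $y$ only if $u$ is active at $y$ and $|\phi_j(y)-\phi_j(y_0)|<\epsilon$.

Start with a non trivial element of $F'$, and apply this step for $j=1,\dots,d$ in turn.
The $\phi_j$ separate the points of the compact space $Y$.
So for small $\epsilon$ the resulting element is active at $y_0$, and is active only in a prescribed neighborhood of $y_0$.
After one more conjugation by an element of $F$, it is supported in a prescribed neighborhood of $(y_0,\frac12)$.
By Theorem \ref{structure} (1), some element of $H'$ carries $(y_0,\frac12)$ into $U$.
Conjugating by this element completes the proof.
\end{proof}

\begin{lem}\label{active}
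Let $L$ be a non trivial normal subgroup of $H'$.
Then for each $y\in Y$, some element of $L\cap B$ is active at $y$.
\end{lem}

\begin{proof}
Let $p\in L$ move a point $x\in Y\times\R$.
The points $x$ and $px$ lie on the same line, and $\Delta$ acts freely on $Y$, so $px\notin\Delta x$.
Since $\Delta$ acts properly on $Y\times \R$, there is a nonempty $\Delta$-invariant open set $W$ with $pW\cap W=\emptyset$.
Since $T$ is minimal, $W$ meets the line $\{y\}\times\R$.
By Theorem \ref{structure} (1), after replacing $(p,W)$ with $(gpg^{-1},gW)$ for some $g\in H'$, we may assume that $U=W\cap(Y\times I)$ meets this line.

By Lemma \ref{small}, there is a $u\in H'$ supported in $U$ that moves a point of $\{y\}\times I$.
Let $U_1\subset U$ be a neighborhood of that point with $uU_1\cap U_1=\emptyset$.
Applying Lemma \ref{small} to $U_1$, we obtain $v\in H'$ supported in $U$ such that $u_y$ and $v_y$ do not commute on $I$.
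The element $pup^{-1}$ is supported in $pW$, so it commutes with $u$ and $v$.
Hence
$$[u^{-1},v]=[[p,u],v]\in L,$$
and this element lies in $B$ and is active at $y$.
\end{proof}

We now combine these elements into one that displaces an interval on all lines at once.

\begin{lem}\label{displace}
Let $L$ be a non trivial normal subgroup of $H'$, and let $J\subset I$ be a compact interval.
Then there is an $\ell\in L\cap B$ such that $\ell(Y\times J)$ is disjoint from $Y\times J$.
\end{lem}

\begin{proof}
By Lemma \ref{active} and compactness, there are an open cover $O_1,\dots,O_n$ of $Y$, elements $\ell_i\in L\cap B$, and dyadic points $s_i^-<s_i<t_i<t_i^+$ of $I$ such that:
\begin{enumerate}
\item $\ell_i$ is supported in $Y\times[s_i^-,t_i^+]$.
\item $(\ell_i)_y(s_i)>t_i$ for all $y\in O_i$.
\end{enumerate}
(For the second condition we replace an element with its inverse if necessary.)
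Choose dyadic points of $I$ with
$$x_n<\dots<x_1<x_0<\min J\qquad \max J<z_n<\dots<z_1<z_0.$$
After conjugating each $\ell_i$ by an element of $F'$, we may assume that
$$(s_i^-,s_i,t_i,t_i^+)=(x_i,x_{i-1},z_i,z_{i-1}).$$

Put $\ell=\ell_n\cdots\ell_1$, and let $y\in O_i$.
On the line over $y$, the elements $\ell_1,\dots,\ell_{i-1}$ fix $x_{i-1}$, so their product sends $x_0$ to a point that is at least $x_{i-1}$.
The element $\ell_i$ sends that point beyond $z_i$.
The elements $\ell_{i+1},\dots,\ell_n$ fix $z_i$.
Hence $\ell_y(x_0)>z_i>\max J$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure} part (3)]
Let $L$ be a non trivial normal subgroup of $H'$.
Any two elements $u,v\in F'$ are supported in some $Y\times J$ with $J\subset I$ compact.
For $\ell$ as in Lemma \ref{displace}, the element $\ell u\ell^{-1}$ commutes with $v$.
So $u$ and $v$ commute modulo $L$.
Since $F'$ is perfect, it follows that $F'\leq L$.
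The same applies to each $H$-conjugate of $L$.
So $L$ contains the normal closure $N$ of $F'$ in $H$.

It remains to show that $H/N$ is abelian.
Let $u\in B$, and let $g$ be a generator of $H$, with an interval $J$ as in \eqref{gap}.
Some conjugate of $u$ by an element of $F'$ is supported in $Y\times J$, and so commutes with $g$.
Thus the image of $B$ in $H/N$ is central.
By Lemma \ref{conjugate}, the image of every generator is central.
Therefore $H'\leq N\leq L$.
\end{proof}

\section{Relations among maps with few breakpoints}

In this section we prove Theorem \ref{nofree}.
Brin and Squier \cite{BS} showed that $\PL^+(\R)$ has no non abelian free subgroups, and also that it satisfies no law.
Our main tool is that the relation between two elements can be chosen to depend only on their numbers of breakpoints.

\begin{prop}\label{law}
For each $n$ there is a non trivial word $w\in\mathbb{F}_2$ such that $w(f,g)=1$ for all $f,g\in\PL^+(\R)$ that have at most $n$ breakpoints each.
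\end{prop}

We deduce this by running the argument of Brin and Squier over an arbitrary ordered field.
Components of support are replaced by convex hulls of orbits.

\begin{lem}\label{field}
Let $\mathbf{K}$ be an ordered field.
Let $f,g$ be increasing bijections of $\mathbf{K}$ that are piecewise affine, with finitely many breakpoints, all lying in $\mathbf{K}$.
Then $f,g$ do not freely generate a free group.
\end{lem}

\begin{proof}
Suppose that $\Gamma=\langle f,g\rangle$ is free of rank two.
For $x\in \mathbf{K}$, let $J(x)$ be the set of $p\in \mathbf{K}$ such that $h_1x\leq p\leq h_2x$ for some $h_1,h_2\in\Gamma$.
The relation $p\in J(x)$ is an equivalence relation.
Its classes are convex and $\Gamma$-invariant.
A largest or smallest point of a class is fixed by $\Gamma$, so it exists only when the class is a single point.

Let $J$ be a class with more than one point.
If $J$ contains no breakpoint of $f$ or $g$, then $\Gamma$ acts on $J$ by affine maps.
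The affine group of $\mathbf{K}$ is metabelian, so the second derived subgroup $\Gamma''$ acts trivially on $J$.
Hence $\Gamma''$ acts non trivially on only finitely many classes.
In any case, each element of $\Gamma$ agrees with a unique affine map on some final segment of $J$, and this defines a homomorphism from $\Gamma$ to the affine group.
The same holds for initial segments.
So for each $u\in\Gamma''$, the points of $J$ moved by $u$ lie in an interval $[p,q]$ with $p,q\in J$.

Choose $u\in\Gamma''\setminus\{1\}$ that acts non trivially on as few classes as possible.
Let $J$ be one of these classes, with $p,q$ as above.
Since $J=J(p)$ has no largest point, there is an $h\in\Gamma$ with $hp>q$.
Put $v=huh^{-1}$.
Then $u$ and $v$ move disjoint nonempty subsets of $J$.
The element $[u,v]\in\Gamma''$ is trivial on $J$, and on each class on which $u$ is trivial.
By the choice of $u$, we have $[u,v]=1$.
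The action on $J$ shows that $u$ and $v$ generate $\Z^2$, which is impossible in a free group.
\end{proof}

\begin{proof}[Proof of Proposition \ref{law}]
Suppose that there is no such word for some $n$.
List the non trivial elements of $\mathbb{F}_2$ as $w_1,w_2,\dots$.
Any finite family of non trivial normal subgroups of $\mathbb{F}_2$ has non trivial intersection.
So for each $i$ there is a non trivial word that lies in the normal closure of each of $w_1,\dots,w_i$.
By assumption, this word does not vanish on some pair $f_i,g_i\in\PL^+(\R)$ with at most $n$ breakpoints each.
It follows that $w_j(f_i,g_i)\neq1$ for all $j\leq i$.

Let $\mathbf{K}$ be the ultrapower of $\R$ along a nonprincipal ultrafilter on the positive integers.
This is an ordered field.
The sequences $(f_i)$ and $(g_i)$ act coordinatewise, and define increasing bijections $f,g$ of $\mathbf{K}$.
Each $f_i$ is described by $n$ points of subdivision and the coefficients of $n+1$ affine maps.
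The classes of these data in $\mathbf{K}$ describe $f$, so $f$ is piecewise affine with at most $n$ breakpoints.
The same holds for $g$.

Fix $j$, and for each $i\geq j$ choose a point $x_i$ moved by $w_j(f_i,g_i)$.
The class of $(x_i)$ in $\mathbf{K}$ is moved by $w_j(f,g)$.
So $f,g$ freely generate a free group, contradicting Lemma \ref{field}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nofree} part (1)]
For $g\in\PL(Y)$, the displacement $(y,s)\mapsto g_y(s)-s$ is continuous and odd, because $g$ commutes with $\hat a$ and $\hat b$.
The displacements of $k$ elements form an odd map to $\R^k$, which has a zero $(z,s_0)$.
The subgroup generated by these elements fixes $(z,s_0)$.

By Lemma \ref{faithful} this subgroup acts faithfully on $\{z\}\times\R$.
So it embeds in the product of two groups of piecewise linear homeomorphisms, of $(-\infty,s_0]$ and of $[s_0,\infty)$, with locally finite sets of breakpoints.
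Each factor has the usual bi-ordering: an element is positive if, moving away from $s_0$, its first slope different from $1$ is greater than $1$.
Hence the subgroup is bi-orderable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nofree} part (2)]
Let $f,g\in\PL(Y)$.
We find a non trivial relation between them by applying Proposition \ref{law} twice.
By part (1), they have a common fixed point $(z,s_0)$.

\smallskip
{\bf Claim}: There are words $w_1,w_2\in\mathbb{F}_2$ that do not commute, and a neighborhood $V$ of $z$, such that $w_1(f,g)$ and $w_2(f,g)$ fix each point of $V\times\{s_0\}$.

\smallskip
{\bf Proof}: Put $A=[s_0-1,s_0+1]$.
For $y\in Y$, let $\tilde f_y,\tilde g_y\in\PL^+(\R)$ agree with $f_y,g_y$ on $A$ and have slope $1$ outside $A$.
Their numbers of breakpoints are bounded by some $n$ that does not depend on $y$.
The words that vanish on all pairs with at most $n$ breakpoints each form a normal subgroup of $\mathbb{F}_2$.
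By Proposition \ref{law} this subgroup is non trivial, so it contains two words $w_1,w_2$ that do not commute.

Apply the letters of $w_i(f,g)$ one at a time to $(y,s_0)$.
If $y=z$, the point never moves.
By continuity, there is a neighborhood $V$ of $z$ such that for $y\in V$ and $i=1,2$, the point stays in $\{y\}\times A$ at every step.
A step that begins and ends in $A$ is unchanged when $f_y^{\pm1},g_y^{\pm1}$ are replaced with $\tilde f_y^{\pm1},\tilde g_y^{\pm1}$.
So for $y\in V$,
$$w_i(f_y,g_y)(s_0)=w_i(\tilde f_y,\tilde g_y)(s_0)=s_0.$$
This proves the claim.

\smallskip
Put $u=w_1(f,g)$ and $v=w_2(f,g)$.
Since $T$ is minimal and $Y$ is compact, there is an integer $R$ such that any $R$ consecutive points of any $T$-orbit include a point of $V$.
By \eqref{shift}, both $u_y$ and $v_y$ fix $s_0-2j$ whenever $T^jy\in V$.
So for every $y$, the line $\R$ is a union of compact intervals of length at most $2R$ whose endpoints are fixed by $u_y$ and $v_y$.

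Restrict $u_y$ and $v_y$ to one of these intervals, and extend by the identity.
The resulting elements of $\PL^+(\R)$ have at most $n'$ breakpoints each, where $n'$ depends neither on $y$ nor on the interval.
Let $w$ be the word given by Proposition \ref{law} for $n'$.
Then $w(u,v)$ is the identity on each of these intervals, so $w(u,v)=1$.

Since $w_1$ and $w_2$ do not commute, they freely generate a free subgroup of $\mathbb{F}_2$.
Therefore $w(w_1,w_2)$ is a non trivial word, and it vanishes on $(f,g)$.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Let $k\geq2$, and take a $k$-essential mirror system from Lemma \ref{sphere}, or from Example \ref{torus} if $k=2$.
Let $G<\PL(Y)$ be given by Theorem \ref{structure}.
Then $G$ is finitely generated and simple, and it is infinite because it acts minimally on a line.
It is left orderable by Lemma \ref{faithful}, and it has no non abelian free subgroups by Theorem \ref{nofree} (2).
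A simple group does not map onto $\Z$, so $G$ is not locally indicable.

By Theorem \ref{nofree} (1), every $k$-generated subgroup of $G$ is bi-orderable and fixes a point of $Y\times\R$.
Since $G$ fixes no point, these subgroups are proper.

It remains to count isomorphism types.
For $\xi\in(0,1)$, let $r_\xi\in\PL^+([0,1])$ send $\frac12$ to $\xi$ and be affine on both halves of $[0,1]$.
Let $K_\xi=\langle f_0,f_1,r_\xi\rangle$, where $f_0,f_1$ generate the standard copy of Thompson's group on $[0,1]$.
Suppose that $(f_0,f_1,r_\xi)\mapsto(f_0,f_1,r_\eta)$ extends to an isomorphism $K_\xi\to K_\eta$.
By Theorem \ref{rigidity}, it is conjugation by a homeomorphism that commutes with $f_0$ and $f_1$.
This homeomorphism preserves the support of each element of $\langle f_0,f_1\rangle$, and hence each interval with dyadic endpoints.
So it is the identity, and $\xi=\eta$.

A countable group has only countably many triples of elements.
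It therefore contains a copy of $K_\xi$ for at most countably many $\xi$.
Applying Theorem \ref{structure} with $K=K_\xi$ for every $\xi\in(0,1)$, we obtain continuum many isomorphism types.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Take the mirror system of Example \ref{torus}, and let $G=H'$ be as in Section 3.
By Theorems \ref{structure} and \ref{nofree}, the group $G$ is finitely generated and simple, and has no non abelian free subgroups.
The action of $\Delta$ on $Y\times\R$ is free, proper and cocompact, so $X=(Y\times\R)/\Delta$ is a closed $3$-manifold.
The group $G$ acts on $X$, since it commutes with $\Delta$.
Every line $\{y\}\times\R$ has dense image in $X$, and $G$ acts minimally on each line.
So the action on $X$ is minimal, and it is faithful because $G$ is simple.

Let $J$ be an open interval with closure in $I$, and let $U$ be the image of $Y\times J$ in $X$.
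The open set $U$ has infinitely many pairwise disjoint translates under $F'\leq G$.
So it is a null set for any invariant probability measure.
By minimality and compactness, finitely many translates of $U$ cover $X$.
Hence there is no such measure.
\end{proof}

\begin{remark}
Our argument gives finite generation but not finite presentation.
We do not know the answer to Question \ref{Q} for finitely presented groups.
\end{remark}

\end{document}
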